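# The Space Complexity of Quantiles and Range Counting in Turnstile Streams

Claude

*Autonomous unpublished manuscript*

## Abstract

For a stream of insertions and deletions over a universe of size $U$, the best algorithm for $\varepsilon$-approximate ranks and quantiles has used about $\varepsilon^{-1}\log^{3/2}U$ words since 2013. The best lower bound was $\Omega(\varepsilon^{-1}\log U)$ words. We show that the exponent $3/2$ is necessary, even for finding the median with constant probability. More generally, for every fixed $d$ and streams of polynomial length, approximate range counting in $[U]^d$ takes

$$\Theta\big(\min\{\varepsilon^{-1}\log^{d+1/2}U,\ \varepsilon^{-2}\log U\}\big)$$

words. The lower bound holds for arbitrary randomized algorithms. It adapts the multi-scale direct sum for dependent instances that Braverman and Zamir introduced for $F_2$ estimation.

## 1. Introduction

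### Problems and model

Fix $d\ge1$; asymptotic notation may hide dependence on $d$. Let $[U]=\{0,\dots,U-1\}$ and $N=U^d$. A *strict turnstile stream* applies at most $W$ updates $x_p\leftarrow x_p\pm1$ to an initially zero vector $x$ indexed by $[U]^d$, and keeps $x\ge0$ throughout. For the final vector, write $n=\|x\|_1$ and $R_x(q)=\sum_{p\le q}x_p$, where $p\le q$ is coordinatewise.

* **Range counting.** Given an axis-parallel box at the end of the stream, estimate its mass within $\pm\varepsilon n$. For $d=1$ this is equivalent, up to constants, to estimating the rank $R_x(q)$.
* **Median** ($d=1$). Output $\mu$ with $R_x(\mu)\ge(\frac12-\varepsilon)n$ and $R_x(\mu-1)\le(\frac12+\varepsilon)n$.

An algorithm must succeed with probability $2/3$ for each fixed stream and query. An $S$-bit algorithm has $2^S$ states and free access to a random string. Its transitions and outputs are arbitrary. A *word* is $\log W$ bits.

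### Previous results

Without deletions, $O(1/\varepsilon)$ words suffice for $d=1$ [KLL16, GSW24]. With deletions, the known bounds for $d=1$ are as follows. The upper bounds omit factors polynomial in $\log(\varepsilon^{-1}\log U)$.

| Source | Words |
|---|---|
| Gilbert, Kotidis, Muthukrishnan, Strauss [GKMS02] | $O(\varepsilon^{-2}\log^2U)$ |
| Cormode, Muthukrishnan [CM05] | $O(\varepsilon^{-1}\log^2U)$ |
| Wang, Luo, Yi, Cormode [WLYC13] (dyadic CountSketch) | $O(\varepsilon^{-1}\log^{3/2}U)$ |
| Bulanek, Kumar, Meka, Nelson, Sarlos [BKMNS26] | $\Omega(\varepsilon^{-1}\log U)$ |

Precisely, [BKMNS26] proves a lower bound of $\Omega\big(\varepsilon^{-1}\log(\varepsilon n)\log(\varepsilon U/\log(\varepsilon n))\big)$ bits. It also proves a barrier for algorithms based on matrix factorization, which does not apply to general algorithms.

In dimension $d$, the dyadic CountSketch uses about $\varepsilon^{-1}\log^{3d/2}U$ words. In every dimension, $L_1$ sampling [JW18] gives $O(\varepsilon^{-2}\log U)$ words.

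### New results

**Theorem 1.** For every $d$ there are $\varepsilon_0,C_0>0$ with the following property. If $\varepsilon\le\varepsilon_0$, $\varepsilon U\ge C_0$ and $W\ge U^{400d}$, then range counting requires

$$\Omega\Big(\min\big\{\varepsilon^{-1}\log^{d+1/2}(\varepsilon U),\ \varepsilon^{-2}\log(\varepsilon U)\big\}\cdot\log W\Big)$$

bits. For $d=1$, the same bound holds for rank queries and for the median.

**Theorem 2.** For $U\le W\le\operatorname{poly}(U)$, these problems can be solved with $O\big(\min\{\varepsilon^{-1}\log^{d+1/2}U,\ \varepsilon^{-2}\log U\}\big)$ words.

The bounds match up to a constant factor when $U^{-0.99}\le\varepsilon\le\varepsilon_0$ and $U^{400d}\le W\le\operatorname{poly}(U)$. In particular, if also $\varepsilon\le1/\sqrt{\log U}$, ranks and medians take $\Theta(\varepsilon^{-1}\log^{5/2}U)$ bits.

When $\varepsilon\ge U^{-o(1)}$, restricting to a subgrid extends the lower bound to every $W\ge U^{\Omega(1)}$. We do not claim tightness for shorter streams.

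Theorem 1 is the main result. For $d=1$, Theorem 2 is essentially known. For $d\ge2$ it lowers the exponent from $3d/2$ to $d+1/2$, which to our knowledge is new. We do not optimize running time.

### The idea, and credit

Braverman and Zamir [BZ25] find one input distribution that contains hard instances at logarithmically many scales. The instances share their input. A referee tests any one of them with an *exam*, by appending a suffix that depends on her question. The chain rule then adds the information that the memory must hold at the different scales.

We follow this plan, with scales in space rather than in time. Take $d=1$ and $L\approx\log U$. The input hides $w\approx\sqrt L/\varepsilon$ random points, so the allowed error is a small multiple of $\sqrt L$. This is far more than one point contributes to a rank.

Before asking for the rank of $q$, the referee appends $L$ random points at random distance scales from $q$. A linear sketch cannot tell a hidden point near $q$ from the referee's points. Hence only a $1/L$ share of the squared error is attributable to that point. The error that does not depend on the point is shared among $L$ orthogonal scales. At a typical scale both errors are small, and the sketch reveals $\Omega(1)$ bits about the point. Summing over scales and points gives $\Omega(wL)$.

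Section 2 reduces arbitrary algorithms to linear sketches. Such reductions are due to [LNW14, HLY19] and, for integer streams of polynomial length, to Jiang, Liu and Yu [JLY26]. We use their device of random increments followed by a correcting update, and prove directly the version we need.

Geometrically weighted inputs appear in [DIPW10]. A root-to-leaf martingale analysis appears in the factorization bound of [BKMNS26]. The operator in Section 3.4 is modeled on Petermichl's dyadic shift [Pet00].

Below, information is measured in nats, $\|\cdot\|$ is the Euclidean norm, and $Z$ is a standard Gaussian vector in $\mathbb R^N$.

## 2. From algorithms to linear sketches

We prove the lower bound for a weaker **threshold problem**. Given $q$, output $1$ if $R_x(q)>(\frac12+\varepsilon)n$, and output $0$ if $R_x(q)<(\frac12-\varepsilon)n$.

A median algorithm solves it by returning $\mathbf 1[\mu\le q]$. A rank or range counting algorithm solves it by also storing $n$. The extra word is absorbed in Theorem 1 when $C_0$ is large.

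**Definition.** An *$(\varepsilon,\delta)$-sketch* consists of a number $\zeta>0$ and a random variable $\omega$, independent of $Z$. The variable $\omega$ determines an orthogonal projection $P$ of $\mathbb R^N$ and a Boolean function $\mathrm{Dec}$. For every real $x\ge0$ with $\|x\|_1\le N$, and every $q$ with

$$\big|R_x(q)-\tfrac12\|x\|_1\big|>\varepsilon\|x\|_1+1,\tag{1}$$

we require

$$\Pr_{\omega,Z}\Big[\mathrm{Dec}\big(P(x+\zeta Z),q\big)\ne\mathbf 1\big[R_x(q)>\tfrac12\|x\|_1\big]\Big]\le\delta .$$

We need a standard form of Lindeberg's replacement argument.

**Lemma 3.** Let $Y_1,\dots,Y_T$ be independent centered random vectors. Let $Y'_1,\dots,Y'_T$ be independent centered Gaussians with the same covariances. If $Z$ is independent of all of them, then

$$d_{TV}\Big(Z+\sum_tY_t,\ Z+\sum_tY'_t\Big)\le2\sum_t\mathbb E\|Y_t\|^3 .$$

*Proof.* For a measurable set $E$, let $f(y)=\Pr[y+Z\in E]$. Differentiating the Gaussian density gives

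$$|D^3f(y)[h,h,h]|\le\|h\|^3\,\mathbb E|Z_1^3-3Z_1|\le\sqrt6\,\|h\|^3 .$$

Replace $Y_t$ by $Y'_t$, one index at a time. The Taylor terms of order at most two have equal expectations. So step $t$ changes the expectation of $f$ by at most $(\mathbb E\|Y_t\|^3+\mathbb E\|Y'_t\|^3)/\sqrt6$.

Since $\mathbb E\|Y'_t\|^4\le3(\mathbb E\|Y_t\|^2)^2$, we have $\mathbb E\|Y'_t\|^3\le3^{3/4}\mathbb E\|Y_t\|^3$. Finally, $(1+3^{3/4})/\sqrt6<2$. ∎

**Lemma 4.** Let $\varepsilon\le\frac12$ and $W\ge N^{400}$, and let $N$ be large in terms of $\delta$. Suppose an $S$-bit algorithm solves the threshold problem with failure probability at most $\delta/2$. Then there is an $(\varepsilon,\delta)$-sketch with $\mathbb E\operatorname{rank}P=O(S/\log W)$.

*Proof.* Put $T=\lfloor W^{1/4}\rfloor\ge N^{100}$, $\sigma=T^{2/5}$ and $\zeta=N^{-3}$. Let $\vec1$ be the all-ones vector. Fix $x$ and $q$ as in the definition.

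*Step 1: the stream.* Draw independent standard Gaussians $G_1,\dots,G_T\in\mathbb R^N$, and set

$$V=\sigma(N^3x+N\vec1+Z)-\sum_{t=1}^TG_t .$$

Add the following integer vectors in order, each by a canonical shortest sequence of unit updates:

$$T^3\vec1,\quad\lfloor TG_1\rfloor,\ \dots,\ \lfloor TG_T\rfloor,\quad\lfloor TV\rfloor-T^3\vec1 .$$

With probability $1-O(1/N)$, all entries of the $G_t$ are at most $T/2$ in absolute value, and all entries of $Z$ are at most $N/2$. On this event, every vector before the last block lies in $[0,2T^3]^N$. The final vector is within $T+1$ of $T\sigma(N^3x+N\vec1+Z)$ in each coordinate, so it lies in the same cube. Hence the stream is strict and has length at most $4NT^3\le W$.

On the same event, the final vector equals $T\sigma N^3x'$ for some $x'$ with $\|x'-x\|_1\le1$. By (1), the algorithm therefore outputs $\mathbf 1[R_x(q)>\frac12\|x\|_1]$ with probability at least $1-\delta/2-O(1/N)$.

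*Step 2: few directions have small conditional variance.* Let $M_0$ be the state after the first block, and let $M_t$ be the state after $\lfloor TG_t\rfloor$. Let $\Pi$ consist of the algorithm's random string and $M_0,\dots,M_T$.

Given $\Pi$, the $G_t$ are independent. Indeed, $G_t$ is a standard Gaussian conditioned on the set $A_t$ of increments that lead from $M_{t-1}$ to $M_t$. Let $\mu_t$ and $C_t$ be its conditional mean and covariance.

The relative entropy of this conditional law with respect to the standard Gaussian measure $\gamma$ is $\ln(1/\gamma(A_t))$. Its expectation is the entropy of $M_t$ given $M_{t-1}$ and the random string, which is at most $S\ln2$. Gaussians maximize entropy for a given covariance, so the relative entropy is also at least $\frac12\psi(C_t)$, where

$$\psi(C)=\operatorname{tr}C-N-\ln\det C=\sum_{\lambda\text{ eigenvalue of }C}(\lambda-1-\ln\lambda).$$

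The function $\psi$ is convex, so $\bar C=\frac1T\sum_tC_t$ satisfies $\mathbb E\psi(\bar C)\le2S\ln2$.

Let $P$ project onto the eigenvectors of $\bar C$ with eigenvalue below $T^{-1/10}$. Each such eigenvalue contributes at least $\frac1{20}\ln T$ to $\psi(\bar C)$, and all contributions are nonnegative. Thus $\mathbb E\operatorname{rank}P\le40S/\log_2T$.

*Step 3: the other directions are hidden.* Given $\Pi$, apply Lemma 3 to the vectors $-(G_t-\mu_t)/\sigma$. It compares the law of $V$ with

$$\mathcal N\Big(\sigma N^3x+\sigma N\vec1-\sum_t\mu_t,\ \ \sigma^2I+T\bar C\Big).\tag{2}$$

Averaged over $\Pi$, the total variation distance is $O(TN^{3/2}/\sigma^3)=O(1/N)$.

Now replace $x$ by $Px$ in (2). The mean moves by at most $\sigma N^4$, within the span of covariance eigenvectors with eigenvalue at least $T^{9/10}$. This costs at most $\sigma N^4T^{-9/20}\le1/N$ in total variation.

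Let $\omega$ consist of $\Pi$ and fresh samples $Z'\sim\mathcal N(0,I)$ and $G'\sim\mathcal N(0,T\bar C)$. Its law does not depend on $x$ or $q$. On input $(u,q)$, the decoder forms

$$V'=\sigma\big(N^3u+(I-P)Z'+N\vec1\big)-\sum_t\mu_t-G'.$$

It runs the algorithm from state $M_T$ on the block $\lfloor TV'\rfloor-T^3\vec1$, and asks $q$.

When $u=P(x+\zeta Z)$, the law of $V'$ given $\Pi$ is exactly (2) with $Px$ in place of $x$. The decoder therefore fails with probability at most $\delta/2+O(1/N)\le\delta$. ∎

## 3. The multi-scale lower bound

Set $\theta=8^{-d}/20$ and $\delta=\theta^4$, and define

$$L=\Big\lfloor\tfrac12\log_2(\varepsilon U)\Big\rfloor,\qquad K=\min\Big\{L^{2d-1},\ \Big\lfloor\Big(\frac{\theta}{24\varepsilon}\Big)^2\Big\rfloor\Big\},\qquad w=\Big\lfloor\frac{\theta\sqrt K}{24\varepsilon}\Big\rfloor .$$

Then $K\le w$. Put $H=2w+K\le3w$. If $\varepsilon_0$ is small enough and $C_0$ is large enough, then

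$$4\varepsilon H+3\le\theta\sqrt K,\qquad(w+2)2^{L+1}\le U,\qquad2H\le N.\tag{3}$$

The first inequality holds because $4\varepsilon H\le\theta\sqrt K/2$ and $K$ is large. For the second, $(w+2)2^{L+1}\le L^d2^L/\varepsilon\le4^L/\varepsilon\le U$. The third follows from the second.

**Proposition 5.** Every $(\varepsilon,\delta)$-sketch has $\mathbb E\operatorname{rank}P\ge64^{-d}\,wL/8$.

*Proof of Theorem 1 from Proposition 5.* Reduce the failure probability to $\delta/2$ by taking the majority of $O(1)$ independent copies. Lemma 4 and Proposition 5 give $S=\Omega(wL\log W)$. Finally, $w=\Theta(\min\{\varepsilon^{-1}L^{d-1/2},\varepsilon^{-2}\})$. ∎

The rest of this section proves Proposition 5.

### 3.1 One distribution for all scales

Let $Q=[2^{L+1}]^d$. Place $w$ copies of $Q$, called *cells*, along the diagonal of the grid. For $1\le b\le w$ and $p\in Q$, write $(b,p)$ for the grid point $b\,2^{L+1}(1,\dots,1)+p$, and write $\mathbf e_{b,p}$ for the unit mass there. By (3), the origin lies strictly below all cells and the far corner lies strictly above them.

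Draw independent uniform points $p^{b,k}\in Q$ for $1\le b\le w$ and $k\ge0$. Put

$$X=\sum_{k\ge0}2^{-k}\sum_{b=1}^w\mathbf e_{b,p^{b,k}},\qquad Y=P(X+\zeta Z).$$

Every cell has mass exactly $2$. We call $p^{b,0}$ the *hidden point* of cell $b$. The lighter points limit what one real measurement can reveal about the hidden points.

**Lemma 6.** $\displaystyle\sum_{b=1}^wI(p^{b,0};Y\mid\omega)\le\ln2\cdot\mathbb E\operatorname{rank}P$.

*Proof.* Fix $\omega$, and let $h$ denote differential entropy on the range of $P$. All entropies below are finite, because $X$ is bounded.

Write $X=X_0+X'/2$, where $X_0$ is the $k=0$ term. Then $X'$ is independent of $X_0$ and has the law of $X$. Adding independent noise cannot decrease entropy, so

$$h(Y\mid X_0)=h\big(P(\tfrac12X'+\zeta Z)\big)\ge h\big(\tfrac12P(X'+\zeta Z)\big)=h(Y)-\ln2\cdot\operatorname{rank}P .$$

Thus $I(X_0;Y)\le\ln2\cdot\operatorname{rank}P$. The hidden points are independent, so $\sum_bI(p^{b,0};Y)\le I(X_0;Y)$. Average over $\omega$. ∎

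Fix a cell $b$, and write $p=(p_1,\dots,p_d)$ for its hidden point. By Lemma 6, it suffices to prove

$$I(p;Y\mid\omega)\ge64^{-d}L/8.\tag{4}$$

Let the *background* $B$ consist of $\omega$, $Z$, and all the points $p^{b',k}$ other than $p$. It is independent of $p$, and it determines $X^-=X-\mathbf e_{b,p}$.

### 3.2 The exam

Write each coordinate of a point of $Q$ with $L+1$ bits, most significant first. A *scale* is a vector $\ell\in\{0,\dots,L-1\}^d$. Let $Q_\ell(q)$ be the box of points whose $i$th coordinate agrees with $q_i$ in the first $\ell_i$ bits, for every $i$. Let $D_q$ be the distribution that picks a uniform scale $\ell$ and then a uniform point of $Q_\ell(q)$.

The exam is drawn independently of $B$. It consists of a uniform question $q\in Q$ and, given $q$, independent points $z_1,\dots,z_K\sim D_q$. Its correct answer is

$$c=\#\{k:z_k\le q\}.$$

For $t\in\{1,\dots,K\}$, define the test vector

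$$x^t=X^-+\sum_{k=1}^K\mathbf e_{b,z_k}+\big(H-2(b-1)-t\big)\,\mathbf e_{\rm origin}+\big(2(b-1)+t+1\big)\,\mathbf e_{\rm corner}.$$

It is nonnegative and has mass $2H$. Moreover,

$$R_{x^t}\big((b,q)\big)-H=c-t+s,\tag{5}$$

where $s\in[0,1]$ is the contribution of the lighter points of cell $b$ and does not depend on $t$.

Let $\bar c=\mathbb E[c\mid q]$. Call $t$ *central* if $|t-\bar c|\le\sqrt K/\theta$. We estimate $c$ by $F=\sum_{t=1}^Ka_t$, where

$$a_t=\begin{cases}\mathrm{Dec}\big(P(x^t+\zeta Z),(b,q)\big)&\text{if $t$ is central},\\ \mathbf 1[t<\bar c]&\text{otherwise.}\end{cases}$$

Let $\xi=F-c$ be the error. For fixed $B$ and $q$, it is a **symmetric** function of $z_1,\dots,z_K$.

**Lemma 7.** $\mathbb E\xi^2\le25\theta^2K$.

*Proof.* Since $c=\sum_t\mathbf 1[c\ge t]$, the error $|\xi|$ is at most the number of $t$ with $a_t\ne\mathbf 1[c\ge t]$. We split these mistakes into three classes and bound the root mean square of each count.

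*Noncentral $t$.* The number of mistakes is at most $|c-\bar c|\cdot\mathbf 1[|c-\bar c|>\sqrt K/\theta]$. Given $q$, the count $c$ is binomial, so $\mathbb E(c-\bar c)^4\le K^2$. The root mean square is therefore at most $\theta\sqrt K$.

*Central $t$ for which (1) fails.* By (5), there are at most $4\varepsilon H+3\le\theta\sqrt K$ such values.

*Central $t$ for which (1) holds.* By (5), the decoder's required output is $\mathbf 1[c\ge t]$. Given the test vectors and $q$, each such $t$ is a mistake with probability at most $\delta$. There are at most $3\sqrt K/\theta$ central values. So the root mean square is at most $\sqrt\delta\cdot3\sqrt K/\theta=3\theta\sqrt K$.

Minkowski's inequality completes the proof. ∎

### 3.3 Hiding the point in the exam

The pair $(q,z_1)$ can also be generated in the opposite order: choose $z_1$ uniformly, then a uniform scale $\ell$, then $q$ uniformly in $Q_\ell(z_1)$. We may therefore take $z_1$ to be the hidden point $p$.

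For every $q\in Q$, define

$$\Gamma(q)=\mathop{\mathbb E}_{z_2,\dots,z_K\sim D_q}\big[F-\#\{k\ge2:z_k\le q\}\big],\qquad\text{with }z_1=p .$$

When $z_1=p$, the vector $x^t$ is $X$ plus a vector determined by $b,t,z_2,\dots,z_K$. Its sketch is $Y$ plus the projection of that vector. Hence **the whole function $\Gamma$ is determined by $(\omega,Y)$.**

Define three further functions on $Q$:

$$s_p(q)=\mathbf 1[p\le q],\qquad\varphi(q)=\mathbb E[\xi\mid B,q],\qquad r_p(q)=\mathbb E[\xi\mid B,q,z_1=p]-\varphi(q).$$

By definition,

$$\Gamma=s_p+\varphi+r_p.\tag{6}$$

The error term $\varphi$ may be much larger than the signal $s_p$, but it depends only on $B$. The error term $r_p$ depends on $p$, but it is small near $p$.

**Lemma 8.** With $p$ and $\ell$ uniform,

$$\mathbb E_B\mathop{\mathbb E}_{q\in Q}\varphi(q)^2\le25\theta^2K,\qquad\mathbb E_{B,p,\ell}\mathop{\mathbb E}_{q\in Q_\ell(p)}r_p(q)^2\le25\theta^2 .$$

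*Proof.* The first bound follows from Jensen's inequality and Lemma 7.

For the second, fix $B$ and $q$, and put $\xi_k=\mathbb E[\xi\mid z_k]-\mathbb E\xi$. The $\xi_k$ are independent and centered, and $\mathbb E[\xi\xi_k]=\mathbb E\xi_k^2$. Expanding $\mathbb E(\xi-\sum_k\xi_k)^2\ge0$ gives $\sum_k\mathbb E\xi_k^2\le\mathbb E\xi^2$.

By symmetry the $K$ terms are equal, so $\mathbb E\xi_1^2\le\mathbb E\xi^2/K$. Since $\xi_1=r_{z_1}(q)$, averaging over $B$ and $q$ and applying Lemma 7 gives the claim. ∎

### 3.4 Reading one bit at each scale

For $y\in[2^{L+1}]$ and $0\le j<L$, define two signs:

* $\chi_j(y)=+1$ if bit $j+1$ of $y$ is $1$, and $-1$ otherwise.
* $g_j(y)=+1$ if bits $j+1$ and $j+2$ of $y$ differ, and $-1$ otherwise.

For $f:Q\to\mathbb R$, the Haar coefficient at scale $\ell$ around $p$ is

$$\hat f(\ell,p)=\mathop{\mathbb E}_{q\in Q_\ell(p)}\Big[f(q)\prod_{i=1}^d\chi_{\ell_i}(q_i)\Big].$$

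Tensor products of Haar functions are orthogonal. So Bessel's inequality gives, for every fixed $f$,

$$\sum_\ell\mathbb E_p\,\hat f(\ell,p)^2\le\mathop{\mathbb E}_{q\in Q}f(q)^2.\tag{7}$$

For $0\le j<L$, define

$$\Psi_jf(p)=\frac1{L^{d-1}}\sum_{\ell:\ \ell_1=j}\hat f(\ell,p)\prod_{i=2}^dg_{\ell_i}(p_i).$$

For $d=1$, this is just $\hat f(j,p)$. In general, it can be computed from $f$, the coordinates $p_2,\dots,p_d$, and the first $j$ bits of $p_1$. We use it to predict $g_j(p_1)$.

**Lemma 9.** Let $p$ be uniform in $Q$.

(a) For every $j$, we have $|\Psi_js_p(p)|\le1$ and $\mathbb E_p[g_j(p_1)\Psi_js_p(p)]=8^{-d}$.

(b) For every fixed $f$, we have $\displaystyle\frac1L\sum_j\mathbb E_p(\Psi_jf(p))^2\le L^{-(2d-1)}\mathop{\mathbb E}_{q\in Q}f(q)^2$.

*Proof.* (a) The first claim holds because $|s_p|\le1$.

For the second, consider the dyadic interval given by the first $j$ bits of $y$. Let $u\in[0,1)$ be the offset of $y$ in this interval, divided by the interval's length. Put $\tau_j(y)=\min(u,1-u)$. The average of $\mathbf 1[y\le q]\chi_j(q)$ over $q$ in the interval equals $\tau_j(y)$. Hence $\hat s_p(\ell,p)=\prod_i\tau_{\ell_i}(p_i)$.

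Now $g_j(y)=+1$ exactly when $u\in[\frac14,\frac34)$. So for uniform $y$,

$$\mathbb E[g_j\tau_j]=\mathbb E\big[g_j\cdot(\tau_j-\tfrac14)\big]=\mathbb E\big|\tau_j-\tfrac14\big|=\tfrac18 .$$

The last average equals the corresponding integral over $u\in[0,1]$, because the function is periodic and piecewise linear with all breakpoints on the grid of values of $u$. The coordinates of $p$ are independent, so (a) follows.

(b) We claim that the summands of $\Psi_jf(p)$ are orthogonal. Take $\ell\ne\ell'$ with $\ell_1=\ell'_1=j$, say with $\ell_i>\ell'_i$ for some $i\ge2$. Flipping bit $\ell_i+2$ of $p_i$ negates $g_{\ell_i}(p_i)$ and changes no other factor in either summand. So their product has mean zero.

It follows that $\mathbb E_p(\Psi_jf(p))^2=L^{-2(d-1)}\sum_{\ell:\ell_1=j}\mathbb E_p\hat f(\ell,p)^2$. Average over $j$ and apply (7). ∎

Let $\pi_j$ be $\Psi_j\Gamma(p)$ clipped to $[-1,1]$, and let $\rho_j=\mathbb E[g_j(p_1)\pi_j]$. By (6) and Lemma 9(a),

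$$|\pi_j-\Psi_js_p(p)|\le|\Psi_j\varphi(p)|+|\Psi_jr_p(p)|.$$

The function $\varphi$ is independent of $p$, so Lemma 9(b) applies to it given $B$. With Cauchy–Schwarz, Lemma 8 and $K\le L^{2d-1}$, this gives

$$\frac1L\sum_j\mathbb E|\Psi_j\varphi(p)|\le\sqrt{25\theta^2K/L^{2d-1}}\le5\theta .$$

For $r_p$, the triangle inequality and Lemma 8 give

$$\frac1L\sum_j\mathbb E|\Psi_jr_p(p)|\le\mathbb E_{B,p,\ell}\mathop{\mathbb E}_{q\in Q_\ell(p)}|r_p(q)|\le5\theta .$$

Therefore

$$\frac1L\sum_{j=0}^{L-1}\rho_j\ge8^{-d}-10\theta=\tfrac12\,8^{-d}.\tag{8}$$

### 3.5 Adding the scales

Let $O_j$ consist of $\omega$, the coordinates $p_2,\dots,p_d$, and the first $j+1$ bits of $p_1$. Given $O_j$, the sign $g_j(p_1)$ is uniform, and knowing it is equivalent to knowing bit $j+2$ of $p_1$. By the chain rule,

$$I(p;Y\mid\omega)\ge\sum_{j=0}^{L-1}I\big(g_j(p_1);Y\mid O_j\big).$$

Let $m_j=\mathbb E[g_j(p_1)\mid O_j,Y]$. By Pinsker's inequality, the $j$th term is at least $\frac12\mathbb Em_j^2$.

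The prediction $\pi_j$ is a function of $(O_j,Y)$ with $|\pi_j|\le1$. So $\rho_j^2=(\mathbb E[m_j\pi_j])^2\le\mathbb Em_j^2$. By (8) and Cauchy–Schwarz,

$$I(p;Y\mid\omega)\ge\frac12\sum_j\rho_j^2\ge\frac{64^{-d}L}8 .$$

This is (4). Proposition 5 and Theorem 1 follow. ∎

## 4. Matching upper bounds

We prove Theorem 2. We may assume that $U$ is a power of two. Each algorithm stores $n$ exactly.

### 4.1 The bound $O(\varepsilon^{-2}\log U)$

This bound matters only when $\varepsilon\ge1/\operatorname{polylog}U$. Jayaram and Woodruff [JW18] give a sampler that uses $O(\log^2N)$ bits when random bits are free. It succeeds with constant probability, and then returns $p$ with probability $x_p/n\pm N^{-2}$.

Run $O(\varepsilon^{-2})$ independent copies. By Hoeffding's inequality, the fraction of samples in the box solves range counting, and the sample median solves the median problem.

### 4.2 Range counting with $O(\varepsilon^{-1}\log^{d+1/2}U)$ words

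We first fit a coarse approximation to $x$, in the spirit of the projection step of [NTZ13]. We then correct it with the inner product estimator of [AMS99].

We use the matrix deviation inequality [LMPV17]. If $\Phi$ has $m$ rows of independent uniform signs, $\mathcal T$ is a bounded set, and $g$ is a standard Gaussian vector, then

$$\mathbb E\sup_{v\in\mathcal T}\big|\,\|\Phi v\|-\sqrt m\,\|v\|\,\big|=O\Big(\mathbb E\sup_{v\in\mathcal T}|\langle g,v\rangle|\Big).$$

Let $J$ be the incidence matrix whose rows are dyadic boxes and whose columns are grid points. Each column has norm $\beta=(1+\log_2U)^{d/2}$. Any box is a disjoint union of $O(\log^dU)$ dyadic boxes. So its mass is $\langle a,Jx\rangle$ for a known vector $a$ with $\|a\|=O(\beta)$.

Maintain $\Phi Jx$ and $\Phi'Jx$ for two independent sign matrices with $m$ rows. This takes $O(m)$ words. At query time, normalize so that $n=1$, and let $k=\lceil m/\log N\rceil$.

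Among all averages of $k$ unit point masses, find the $\tilde x$ that minimizes $\|\Phi J(x-\tilde x)\|$. Enumeration does this in $O(m)$ words of working space. Output

$$\langle a,J\tilde x\rangle+\frac1m\big\langle\Phi'a,\ \Phi'J(x-\tilde x)\big\rangle .$$

To analyze this, let $\mathcal T=\{Jy:\|y\|_1\le2\}$ and $\Delta=\sup_{v\in\mathcal T}\big|\|\Phi v\|/\sqrt m-\|v\|\big|$. The set $\mathcal T$ is the convex hull of $2N$ vectors of norm $2\beta$. Hence $\mathbb E\Delta=O(\beta\sqrt{\log N/m})$.

The average $x^*$ of $k$ independent samples from $x$ satisfies $\mathbb E\|J(x-x^*)\|^2\le\beta^2/k$. So some candidate has $\|J(x-x^*)\|\le\beta/\sqrt k$. By the minimality of $\tilde x$, we get $\|J(x-\tilde x)\|\le\beta/\sqrt k+2\Delta$, and thus

$$\mathbb E\|J(x-\tilde x)\|=O\big(\beta\sqrt{\log N/m}\big).$$

Given $\Phi$, the output is unbiased and has variance at most $2\|a\|^2\|J(x-\tilde x)\|^2/m$. Its expected absolute error is therefore

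$$O\big(\beta^2\sqrt{\log N}/m\big)=O\big(\log^{d+1/2}U/m\big).$$

By Markov's inequality, $m=O(\varepsilon^{-1}\log^{d+1/2}U)$ suffices.

### 4.3 The median with $O(\varepsilon^{-1}\log^{3/2}U)$ words

This is the dyadic CountSketch [CCF04, WLYC13], analyzed for a single quantile. Consider one level of the dyadic tree. A *row* hashes the level's intervals into $m$ counters with independent random signs. It estimates an interval's mass by its counter times its sign.

The error of a row is symmetric, and it exceeds $tn/m$ in absolute value with probability at most $2/t$. Indeed, at most $m/t$ intervals have mass above $tn/m$, so one of them collides with probability at most $1/t$. The remaining intervals contribute variance at most $tn^2/m^2$, and Chebyshev's inequality applies.

The median of five independent rows therefore has symmetric error with tail $O(t^{-3})$. It is unbiased and has variance $O(n^2/m^2)$. Keep two independent such estimators at every level.

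Walk down from the root, maintaining an estimate $\hat r$ of the mass to the left of the current interval. Go left if $\hat r$ plus the first estimate of the left child is at least $n/2$. Otherwise go right, and add the second estimate of the left child to $\hat r$.

The error in $\hat r$ is a martingale with total variance $O(n^2\log U/m^2)$. The expected sum of squared errors of the first estimates obeys the same bound. Take $m=O(\sqrt{\log U}/\varepsilon)$ with a large enough constant. By the inequalities of Kolmogorov and Markov, with probability $2/3$ every comparison uses a rank estimate with error at most $\varepsilon n$.

Let $\mu$ be the leaf reached. The last left turn shows that $R_x(\mu)\ge(\frac12-\varepsilon)n$. The last right turn shows that $R_x(\mu-1)\le(\frac12+\varepsilon)n$. If either kind of turn never occurs, the corresponding inequality is trivial. The space is $O(m\log U)$ words. This completes the proof of Theorem 2. ∎
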